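\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{tikz}

\newcommand{\NULL}{\texttt{NULL}}
\newcommand{\Nxt}{\texttt{Next}}
\newcommand{\Loc}{\texttt{Locate}}
\newcommand{\Spl}{\texttt{Split}}
\newcommand{\Outm}{\texttt{Outermost}}
\newcommand{\good}{\mathit{good}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\midc}{mid}
\DeclareMathOperator{\rank}{rank}
\DontPrintSemicolon
\SetArgSty{textnormal}

\newtheorem{theorem}{Theorem}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}

\title{Triangulations and Shortest Paths in Simple Polygons in Near-Linear Time and Constant Workspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

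\begin{document}

\maketitle

\begin{abstract}
We show that a simple polygon with $n$ corners, stored in read-only memory, can be triangulated in $O(n\log^5 n)$ time with constant workspace, that is, with $O(\log n)$ bits. Within the same workspace, we compute the shortest path between two points and the convex hull in $O(n\log^6 n)$ time, and the trapezoidal decomposition and the visibility polygon of a point in $O(n\log^4 n)$ time. We also decide in $O(n\log^4 n)$ time whether a polygon in general position is simple. All the algorithms are deterministic. The best previous worst-case bound with constant workspace was quadratic for each of these problems.

The results rest on an encoding of a position in the trapezoidal decomposition by $O(\log n)$ bits. From this encoding one can compute those of the neighboring positions, and a tour of the whole decomposition takes polylogarithmic time per step on average.
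\end{abstract}

\section{Introduction}

The basic problems on a simple polygon with $n$ corners can be solved in linear time if linear space is available. This is true of the convex hull \cite{melkman}, the visibility polygon of a point \cite{joe}, triangulation and simplicity testing \cite{chazelle}, and therefore also of the shortest path between two points \cite{lee}. With a read-only input and a constant number of variables, the known algorithms are much slower. Asano, Mulzer, Rote, and Wang \cite{amrw} compute the trapezoidal decomposition and shortest paths in $O(n^2)$ time, and they ask for a subquadratic algorithm for the visibility polygon. Asano et al.~\cite{abbkmrs} triangulate in $O(n^2)$ time.

Later work has mostly traded space for time. With $s$ words of workspace, Har-Peled \cite{harpeled} finds shortest paths and Aronov et al.~\cite{aronov} find triangulations in $O(n^2/s)$ expected time for a wide range of $s$. Oh and Ahn \cite{ohahn} obtain $O(n^2/s)$ deterministically for both problems. These bounds are near-linear only if the workspace is near-linear. Barba et al.~\cite{stack,fewvars} compute the convex hull and the visibility polygon in $O(n\log^2 n)$ time with $O(\log n)$ words, but their methods need at least quadratic time in the worst case with $O(1)$ words. See \cite{survey} for a survey. For sorting, a quadratic time-space product is unavoidable \cite{beame}, and one might suspect the same of triangulation and shortest paths.

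A few problems are known to admit algorithms that are both fast and small. Abrahamsen \cite{abrahamsen} finds the separating common tangents of two simple polygons in linear time and constant workspace, and Abrahamsen and Walczak \cite{aw} do so for all common tangents of two disjoint polygons. Here the output has constant size. Asano and Kirkpatrick \cite{ak} triangulate a monotone polygon in $O(n\log n)$ time and constant workspace.

We show that near-linear time and constant workspace can be had simultaneously for all the problems in the first paragraph, in arbitrary simple polygons.

\begin{center}
\begin{tabular}{llc}
Problem & Time with $O(1)$ words & Theorem\\ \hline
Trapezoidal decomposition & $O(n\log^4 n)$ & \ref{thm:nav}\\
Triangulation & $O(n\log^5 n)$ & \ref{thm:tri}\\
Convex hull & $O(n\log^6 n)$ & \ref{thm:hull}\\
Shortest path & $O(n\log^6 n)$ & \ref{thm:path}\\
Visibility polygon & $O(n\log^4 n)$ & \ref{thm:vis}\\
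Simplicity test & $O(n\log^4 n)$ & \ref{thm:simple}
\end{tabular}
\end{center}

\noindent
We know of no earlier subquadratic constant-workspace algorithm for any of them. For triangulation and shortest paths, our bounds also improve on $O(n^2/s)$ for every $s=o(n/\log^6 n)$.

The central result is Theorem \ref{thm:nav}, which lets an algorithm walk in the trapezoidal decomposition without storing it. We group the trapezoids into a hierarchy of cells with $O(\log n)$ levels. Storing the cells that contain the current trapezoid by pointers would take $\Theta(\log^2 n)$ bits. Instead we store, for each cell, only the few blocks of the input array that determine it. This takes $O(1)$ bits per level, and we show that a cell can be recovered from its blocks in time near-linear in their size.

Several ingredients are borrowed. Using the chords of dyadic subchains to guide a search in a longer chain goes back to Chazelle \cite{chazelle}; see also the simplified algorithm of Dallant and Iacono \cite{dallant}. Oh and Ahn \cite{ohahn} also base a subdivision on evenly spaced corners, and recomputing a block on demand is the principle of the compressed stack \cite{stack}. Other debts are noted where they arise.

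\subsection{Notation and some basic definitions}

The input is a read-only array, the output is a write-only stream, and \emph{constant workspace} means $O(1)$ words of $O(\log n)$ bits, including any recursion stack. Coordinates are only used in sign tests of constant-degree polynomials in $O(1)$ of them, and such a test takes constant time. An auxiliary point is represented by the indices of the $O(1)$ input points that define it. We write $x\pm\eps$ for an abscissa infinitesimally to the right or left of $x$.

Let $P$ be a simple polygon with corners $p[0],\ldots,p[n-1]$, and let $p[n]=p[0]$. After a scan, we may assume that the order is counterclockwise and that $p[0]$ is leftmost. Edge $i$ goes from $p[i]$ to $p[i+1]$, and we identify edges and corners with their indices. We assume \emph{general position}: the corners and query points are distinct, and no three are collinear. A symbolic shear \cite[Chapter 6]{book} makes their abscissae distinct. Sections \ref{sec:search} and \ref{sec:nav} use only the distinctness of the abscissae, so they apply to any simple polygon after such a shear.

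A \emph{chain} $A$ is a sequence of consecutive edges of some counterclockwise simple polygon, possibly all of them, whose corners have distinct abscissae. Its $|A|$ edges are numbered in order. Let $a$ and $b$ be interior points of edges $i<j$ of $A$. The segment $ab$ is a \emph{chord} of $A$ if
\begin{itemize}
\item it is vertical and meets $A$ only in $a$ and $b$,
\item it lies on the left of the directed chain $A$ at both $a$ and $b$, and
\item the closed curve that follows $A$ from $a$ to $b$ and returns along the segment is counterclockwise.
\end{itemize}
The closed region bounded by this curve is the \emph{pocket} of the chord. The rest of $A$ is disjoint from the pocket, because it leaves $a$ and $b$ on the outside and never meets the curve again.

If edges $i<j$ are joined by a chord, we call $(i,j)$ a \emph{trapezoid} of $A$. By Lemma \ref{lem:two} below, the chords joining them sweep out a geometric trapezoid or triangle, which we identify with the pair. Its \emph{inner} side is the vertical side towards which edge $i$ is directed, and the other is its \emph{outer} side. The trapezoid \emph{surrounds} the corners $v$ with $i<v\le j$. We say that $(i',j')$ is \emph{inside} $(i,j)$ if $i\le i'<j'\le j$.

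The \emph{wall} of a corner $v$ of $P$ is the maximal vertical segment in $P$ containing $v$; it may be a single point. Let $E(v)$ be the set of the at most four edges touching the wall. The next lemma collects standard facts \cite{ci,fm}. See Figure \ref{fig:dec}.

\begin{lemma}\label{lem:tree}
The walls cut $P$ into the trapezoids of the chain $0,\ldots,n-1$. Each trapezoid contains exactly two corners, its \emph{inner} and \emph{outer node}, which lie on the respective sides. Seen as connections between their nodes, the trapezoids form a tree $T$ on the corners. At most three trapezoids meet at a corner $v$, and their edges make up $E(v)$. If $T$ is rooted at $p[0]$, the only trapezoid at the root is $(0,n-1)$, and the corners descending from a trapezoid are those it surrounds. A pocket has the same structure, with its chord as the root.
\end{lemma}

\begin{figure}
\centering
\begin{tikzpicture}[xscale=1.25,yscale=0.85]
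\draw[thick] (0,2)--(2,0)--(9,0.5)--(5,2)--(8,4)--(3,4.5)--cycle;
\draw[dashed] (2,0)--(2,3.667) (3,4.5)--(3,0.071) (5,0.214)--(5,4.3);
\node[left] at (0,2) {$p[0]$};
\node[below] at (2,0) {$p[1]$};
\node[right] at (9,0.5) {$p[2]$};
\node[right] at (5.45,2.1) {$p[3]$};
\node[right] at (8,4) {$p[4]$};
\node[above] at (3,4.5) {$p[5]$};
\node at (1.25,1.9) {\small$(0,5)$};
\node at (2.5,2) {\small$(1,5)$};
\node at (4,2.2) {\small$(1,4)$};
\node at (5.9,0.9) {\small$(1,2)$};
\node at (5.9,3.5) {\small$(3,4)$};
\end{tikzpicture}
\caption{A polygon with its walls dashed. The trapezoid $(1,4)$ has outer node $5$ and inner node $3$, and it surrounds the corners $2,3,4$. We have $E(3)=\{1,2,3,4\}$.}
\label{fig:dec}
\end{figure}

Consider a generic vertical ray that starts on the part of $A$ bounding a pocket and leaves $A$ on its left. It stays in the pocket until it first meets this part again, and there it ends a chord. This has the following consequences.

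\begin{observation}\label{obs:nest}
\begin{enumerate}
\item[(a)] If $(i,j)$ and $(i',j')$ are trapezoids of $A$ with $i<i'<j$, then $j'\le j$. Hence the trapezoids surrounding a given corner are linearly ordered from the innermost to the outermost.
\item[(b)] Let $I$ be a subchain of $A$, and let $\sigma$ be a trapezoid of $A$ with both edges in $I$. Then $\sigma$ is a trapezoid of $I$, and every trapezoid of $I$ inside $\sigma$ is a trapezoid of $A$.
\end{enumerate}
\end{observation}

We need two simple scanning procedures. Both use constant workspace.

\begin{lemma}\label{lem:two}
Let $e$ and $f$ be distinct edges of a chain, and let $J$ be a subchain containing $f$. The abscissae at which an open vertical segment joins interior points of $e$ and $f$ without meeting $J$ form an open interval, possibly empty. It can be computed in $O(|J|)$ time.
\end{lemma}

\begin{proof}
Let $Z$ be the open region between $e$ and $f$ over their common range of abscissae. Follow $J$ from $f$ in each direction. It can only enter $Z$ through a vertical side, so each visit to $Z$ blocks a prefix or a suffix of the range, according to the side of entry. We keep the longest prefix and the longest suffix.
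\end{proof}

In particular, we can test in $O(|A|)$ time whether a pair of edges is a trapezoid of $A$, and find its sides. For a trapezoid $\sigma$ of $A$ surrounding $v$, let $\Nxt(A,v,\sigma)$ be the next one outwards that surrounds $v$. Let $\Nxt(A,v,\NULL)$ be the innermost one. The value is $\NULL$ if there is no such trapezoid.

\begin{lemma}\label{lem:next}
$\Nxt(A,v,\sigma)$ can be computed in $O(|A|)$ time.
\end{lemma}

\begin{proof}
Let $z=v$ if $\sigma=\NULL$. Otherwise, let $z$ be the corner of $A$ with the abscissa of the outer side of $\sigma$. If the desired trapezoid exists, apply Lemma \ref{lem:tree} to the pocket of one of its chords. The trapezoids surrounding $v$ form the path from $v$ to the root, so the desired one has the node $z$. Its edges are therefore among the two edges at $z$ and the first edges of $A$ above and below $z$. We test these at most six pairs and return the innermost trapezoid that surrounds $v$ and comes after $\sigma$, if there is one.
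\end{proof}

\section{Searching among nested trapezoids}\label{sec:search}

Let $\mu$ be a corner between two edges of a chain $A$, and suppose that some of the trapezoids surrounding $\mu$ are called \emph{good}. Suppose that this property is \emph{monotone}: a trapezoid that surrounds $\mu$ and is inside a good one is good. In this section, we find the outermost good trapezoid using few tests of goodness. This is the subroutine with which we recover cells in Section \ref{sec:nav}.

A sequence $K$ has \emph{height} $h=\lceil\log_2|K|\rceil$. If $h\ge1$, its \emph{first half} $K'$ consists of the first $2^{h-1}$ elements, and its \emph{second half} $K''$ of the rest. For a sequence of edges, $\midc(K)$ is the corner between the halves. The sequences obtained from a given one by halving zero or more times are its \emph{pieces}.

We call a procedure a \emph{halving recursion} if it acts on a piece $K$ as follows. It sets $I=K'$, and while $|I|>1$, it calls itself on $I$ and then replaces $I$ by $I'$ or $I''$. It remembers nothing but $K$ and $I$ during a recursive call, and its other work uses constant workspace.

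\begin{observation}\label{obs:rec}
A halving recursion uses constant workspace. If a call of height $h$ takes $O(2^hh^c)$ time apart from its recursive calls, then it takes $O(2^hh^{c+1})$ time in total.
\end{observation}

\begin{proof}
The pieces of the active calls are nested and have distinct heights. A piece is determined by its height and any of its elements. Hence the stack is described by one element of the smallest piece and one bit per height. The worst-case time satisfies $T(h)\le\sum_{g<h}T(g)+O(2^hh^c)$. Thus $S(h)=\sum_{g\le h}T(g)$ satisfies $S(h)\le 2S(h-1)+O(2^hh^c)$.
\end{proof}

\subsection{Shooting a ray from an unknown point}

We first treat the case where one edge $e$ of the trapezoid is known. After a rotation by $\pi$ if necessary, $e$ is directed to the right, from abscissa $x_0$ to $x_1$. Let $B$ be the part of $A$ after $e$. For a subchain $K$ of $B$ and $x\in[x_0,x_1)$, let $h_K(x)$ be the first edge of $K$ hit by the upward ray from $e$ at abscissa $x+\eps$, if any. We want to find $h_B(\xi)$ for a number $\xi$ that is only accessible through tests of the form ``$\xi\ge y$''.

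The function $h_K$ need not be monotone, since $K$ can wind around itself and around $e$. As is usual in visibility algorithms \cite{joe}, we deal with this by counting turns. Let $\theta(e)\in(-\pi/2,\pi/2)$ be the direction of $e$, and obtain $\theta(f)$ for each edge $f$ of $B$ by adding up the turning angles from $e$ to $f$. The \emph{class} of an angle $\theta$ is $\lfloor\theta/\pi-1/2\rfloor$. It is even exactly for the directions pointing left. Let $t(f)$ be the class of $\theta(f)$. Let $c(f)$ be the number of times $B$ crosses the downward ray from $e$ at $x_0+\eps$ before reaching $f$, counting $+1$ for a crossing from left to right and $-1$ otherwise. The \emph{level} of $f$ is
$$\ell(f)=t(f)-4c(f).$$

\begin{lemma}\label{lem:level}
If a chord of $A$ joins $e$ to an edge $f$ of $B$, then $\ell(f)=0$. If $x'<x$ and both $f=h_K(x)$ and $f'=h_K(x')$ exist, then $\ell(f')\ge\ell(f)$, and if both levels are $0$, then $f'\ge f$.
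\end{lemma}

\begin{proof}
A simple closed curve turns by $2\pi$ if it is counterclockwise and by $-2\pi$ otherwise. In the first statement, the boundary of the pocket therefore descends the chord with angle $3\pi/2$. The edge $f$ points left, so $t(f)=0$. The points just below $e$ are outside the pocket, so $c(f)=0$.

For the second statement, let the rays hit $K$ at $b$ and $b'$. Consider the simple closed curve that follows $e$ to the right between the rays, goes up to $b$, follows $K$ forwards or backwards to $b'$, and goes down. Let $\alpha=0$ if the curve leaves $b$ pointing left, and $\alpha=1$ otherwise. Define $\beta$ in the same way for its arrival at $b'$. The curve ascends with angle $\pi/2$, so it leaves $b$ in class $-\alpha$ and reaches $b'$ in class $-\alpha+t(f')-t(f)$. Neither $f$ nor $f'$ crosses the downward ray, so the winding number of the curve around the points just below $e$ is $c(f')-c(f)$.

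If the curve is counterclockwise, it descends with angle $3\pi/2$ and thus reaches $b'$ in class $\beta$, and the winding number is $0$. If it is clockwise, it descends with angle $3\pi/2-4\pi$ and reaches $b'$ in class $\beta-4$, and the winding number is $-1$. In both cases,
$$\ell(f')-\ell(f)=\alpha+\beta\ge0.$$
If both levels are $0$, then $\alpha=0$ and $t(f)$ is even. Hence the curve follows $K$ forwards, and $f'\ge f$.
\end{proof}

Call an edge of a piece $K$ \emph{early} if its level is negative, or if it has level $0$ and belongs to $K'$. Let $\xi_K$ be the least $x$ such that $h_K(x)$ exists and is early, or $\infty$ if there is none. By Lemma \ref{lem:level}, whenever $h_K(x)$ exists,
\begin{equation}\label{eq:early}
h_K(x)\text{ is early}\iff x\ge\xi_K.
\end{equation}
Algorithm \ref{alg:locate} never stores the second argument of $\Loc$. It only compares it with known numbers.

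\begin{algorithm}[ht]
\SetKwProg{Proc}{procedure}{}{}
\Proc{$\Loc(J,\xi)$}{
  $I\gets J$\;
  \While{$|I|>1$}{
    \leIf{$\xi\ge\Spl(I)$}{$I\gets I'$}{$I\gets I''$}
  }
  \Return{the edge of $I$}\;
}
\Proc{$\Spl(K)$}{
  $f\gets\Loc(K',\xi_K)$\;
  \lIf{$\ell(f)=0$ and $h_K(x)=f$ for some $x$}{\Return{the least such $x$}}
  \Return{$\infty$}\;
}
\caption{$\Loc$ and $\Spl$}
\label{alg:locate}
\end{algorithm}

\begin{lemma}\label{lem:locate}
If $h_B(\xi)$ exists and has level $0$, then $\Loc(B,\xi)$ returns it. With $m=|A|$, this takes $O(\log m)$ comparisons with $\xi$, a further $O(m\log^2m)$ time, and constant workspace.
\end{lemma}

\begin{proof}
We prove two statements about a piece $K$ by induction on its height.
\begin{enumerate}
\item[(i)] If $|K|>1$ and $h_K(x)$ has level $0$, then $h_K(x)\in K'$ if and only if $x\ge\Spl(K)$.
\item[(ii)] If $h_K(x)$ has level $0$, then $\Loc(K,x)$ returns it.
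\end{enumerate}
If $h_K(\xi_K)$ exists and has level $0$, then it equals $h_{K'}(\xi_K)$. By (ii) for $K'$, it is the edge $f$ found by $\Spl(K)$, which therefore returns $\xi_K$. Now (i) follows from \eqref{eq:early}. Otherwise, Lemma \ref{lem:level} shows that no edge of level $0$ in $K'$ is a value of $h_K$. Then $\Spl(K)=\infty$, and (i) holds again. Statement (ii) follows from (i), since $h_I(x)=h_K(x)$ as long as $I\subseteq K$ contains that edge.

To have the levels available, we keep one global cursor consisting of an edge and its level. It moves to an adjacent edge in constant time, and we move it into $K$ before calling $\Spl(K)$. By \eqref{eq:early}, we have $\xi_K<y$ if and only if the last value taken by $h_K$ to the left of $y$ exists and is early. This is decided by two scans of $K$. The first finds the largest $y'\le y$ such that the ray at $y'-\eps$ hits $K$, and the second shoots that ray. The final test in $\Spl$ is Lemma \ref{lem:two}. Hence $\Spl$ is a halving recursion to which Observation \ref{obs:rec} applies with $c=1$. The calls made by $\Loc(B,\xi)$ have distinct heights, which gives the bound.
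\end{proof}

\subsection{The general case}

Algorithm \ref{alg:outer} finds the first edge of the outermost good trapezoid by binary search in the part of $A$ before $\mu$. The middle corner of the current interval $I$ may lie deep in a pocket bounded by $I$ alone, where the trapezoids say nothing about which half to choose. A recursive call on $I$ climbs out of that pocket.

\begin{algorithm}[ht]
$\sigma\gets\Nxt(A,\mu,\NULL)$\;
\lIf{$\sigma=\NULL$ or not $\good(\sigma)$}{\Return{$\NULL$}}
$I\gets$ the part of $A$ before $\mu$\;
\While{$|I|>1$}{
  $\rho\gets\Outm(I,\midc(I),\text{``is a trapezoid of $A$''})$\;
  $\sigma\gets\Nxt(A,\midc(I),\rho)$\;
  \eIf{$\sigma=(i,j)\ne\NULL$ and $i\in I$ and ($j<\mu$ or $\good(\sigma)$)\nllabel{line:test}}{$I\gets I'$\;}{$I\gets I''$\;}
}
$e\gets$ the edge of $I$;\quad $B\gets$ the part of $A$ after $e$\;
\Return{$(e,\Loc(B,\xi))$, with $\xi$ as in the proof of Theorem \ref{thm:search}}\;
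\caption{$\Outm(A,\mu,\good)$}
\label{alg:outer}
\end{algorithm}

\begin{theorem}\label{thm:search}
For a monotone property, Algorithm \ref{alg:outer} returns the outermost good trapezoid surrounding $\mu$, or $\NULL$ if there is none. With $m=|A|$, it uses $O(\log m)$ tests of goodness, a further $O(m\log^3m)$ time, and constant workspace.
\end{theorem}

\begin{proof}
The first two lines settle the case that no trapezoid is good. Otherwise, let $\sigma^*=(i^*,j^*)$ be the answer. We show that $i^*\in I$ throughout the loop. The property in the recursive call is monotone by Observation \ref{obs:nest}(b). By induction, $\rho$ is the outermost trapezoid of $A$ that surrounds $\midc(I)$ and has both edges in $I$. Hence $\sigma$ is the innermost one that surrounds $\midc(I)$ and has an edge outside $I$.

If $i^*\in I'$, then $\sigma^*$ surrounds $\midc(I)$, and $j^*\notin I$. So $\sigma$ exists and is inside $\sigma^*$, and the test in line \ref{line:test} succeeds. Conversely, suppose the test succeeds. Then $i\in I'$, and $j$ comes after $I$. If $j\ge\mu$, then $\sigma$ is good, so $i^*\le i$ and $i^*\in I'$. If $j<\mu$, then $i^*\in I''$ would give $i<i^*<j<j^*$, contrary to Observation \ref{obs:nest}(a). Thus the loop ends with $e=i^*$.

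Assume as before that $e$ points right, and let $\xi$ be the abscissa of the outer, that is, the left side of $\sigma^*$. Then $j^*=h_B(\xi)$, and this edge has level $0$ by Lemma \ref{lem:level}. It remains to compare $\xi$ with a finite number $y$. We claim that $\xi<y$ if and only if a chord of $A$ at abscissa $y-\eps$ joins $e$ to a later edge $j$ such that $j<\mu$ or $(e,j)$ is good. Let $\lambda$ be the chord of $\sigma^*$ at $\xi+\eps$. If $\xi<y$, the upward ray at $y-\eps$ starts in the pocket of $\lambda$, so it gives a trapezoid $(e,j)$ inside $\sigma^*$, as required. If $\xi\ge y$ and there is a chord at $y-\eps$ from $e$ to a later edge $j$, then $\lambda$ lies in its pocket and $(e,j)\neq\sigma^*$. So $(e,j)$ surrounds $\mu$ and is not good. This proves the claim. A comparison therefore costs $O(m)$ time and one test of goodness, and Lemma \ref{lem:locate} gives $j^*$.

The recursive calls form a halving recursion on the pieces of the part of $A$ before $\mu$. The second and third arguments of such a call need not be stored, since they are determined by its piece and that of its caller. A call of height $h$ makes $O(h)$ tests of goodness, which we charge to the caller. In turn, it pays for $O(h^2)$ tests made by its at most $h$ recursive calls, each taking $O(2^h)$ time. Its other work takes $O(2^hh^2)$ time by Lemmas \ref{lem:next} and \ref{lem:locate}. Only one search by Algorithm \ref{alg:locate} is active at a time. Observation \ref{obs:rec} with $c=2$ completes the proof.
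\end{proof}

\section{Walking in the trapezoidal decomposition}\label{sec:nav}

In this section, trapezoids are those of $P$ unless another chain is named. Let $H=\lceil\log_2n\rceil$. For $0\le k\le H$, a \emph{$k$-block} consists of the edges $i$ with a common value of $\lfloor i/2^k\rfloor$. A trapezoid is \emph{$k$-long} if its edges lie in different $k$-blocks. For $k<H$, the trapezoid $(0,n-1)$ is $k$-long, so every trapezoid has a nearest $k$-long ancestor in $T$, possibly itself. The pair of blocks of this ancestor is its \emph{$k$-label}.

A \emph{$k$-cell} consists of all trapezoids with a given $k$-label, and its \emph{spine} consists of the $k$-long ones. All trapezoids together form the only $H$-cell. The \emph{support} of a $k$-cell is the set of $k$-blocks that contain an edge of $E(v)$ for some node $v$ of a trapezoid in the cell.

\begin{lemma}\label{lem:cells}
Let $k<H$.
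\begin{enumerate}
\item[(a)] A $k$-cell is connected in $T$, and its spine is a path directed away from the root. If the spine has the end nodes $u$ and $v$, the support consists of the at most eight blocks meeting $E(u)\cup E(v)$.
\item[(b)] Every $k$-cell is contained in a $(k+1)$-cell.
\item[(c)] There are $O(n/2^k)$ $k$-cells.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let the label be $(I,J)$. All spine trapezoids surround the last corner of $I$, so they lie on the path from that corner to the root. A trapezoid nested between two of them also has its edges in $I$ and $J$. Hence the spine is a path, say from $u$ down to $v$. The rest of the cell consists of subtrees hanging from nodes of the spine other than $u$. The first trapezoid of such a subtree has both edges in one block, and so have all its descendants. If the subtree hangs from $v$, this block meets $E(v)$. If it hangs from the node between spine trapezoids $(i,j)$ and $(i',j')$, it surrounds only corners in $(i,i']$ or only corners in $(j',j]$. Then the block is $I$ or $J$, and both of these meet $E(v)$.

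(b) If $I$ and $J$ lie in different $(k+1)$-blocks, these form the $(k+1)$-label of the whole cell. Otherwise, no trapezoid of the cell is $(k+1)$-long, so all belong to the $(k+1)$-cell of its outermost trapezoid.

(c) Place the $k$-blocks on a circle and draw each label as a segment. By Observation \ref{obs:nest}(a), no two segments cross. So there are fewer than $2\lceil n/2^k\rceil$ of them.
\end{proof}

The next lemma is the main step. It says that a cell can be recovered from its support without reading the rest of the polygon.

\begin{lemma}\label{lem:support}
Let $k<H$. Suppose we are given a chord of a trapezoid $\tau$ and $O(1)$ $k$-blocks that include the support of the $k$-cell of $\tau$. Then we can compute the nodes of $\tau$ and this support in $O(2^k(k+1)^3)$ time and constant workspace.
\end{lemma}

\begin{proof}
Let $E$ be the union of the given blocks. From a chord of any trapezoid in the cell, we can find its nodes by scanning $E$: they are the first endpoints of edges of $E$ met when the chord slides left and right between its two edges. Another scan gives $E(v)$ for such a node $v$, and thereby a chord of each trapezoid at $v$. By Lemma \ref{lem:cells}(a), it therefore suffices to find a chord in each of the two end trapezoids of the spine. We use up to three searches. Each involves a polygon $R\subseteq P$, a chain $A$ on its boundary, and a corner $\mu$.

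\emph{Reaching the spine.} If both edges of $\tau$ lie in one block, let $R=P$, let $A$ be that block, and let $\mu$ be the inner node of $\tau$. We search for the outermost ancestor of $\tau$ with both edges in $A$. Its parent is on the spine, and we replace $\tau$ by that parent.

\emph{Following the spine.} Now let $\tau$ be on the spine, and choose one of its two vertical sides. Cut $P$ along a non-vertical segment joining the two edges of $\tau$ strictly between its sides, and let $R$ be the part containing the chosen side. Let the counterclockwise boundary of $R$ traverse the cut from $a$ to $b$. We place $a$ nearer to the chosen side than $b$, and by a scan we give both points abscissae that no corner in $E$ has. Let $A$ consist of the part of the block of $a$ before $a$, the cut, and the part of the block of $b$ after $b$. Let $\mu=a$. We search for the last spine trapezoid in the chosen direction.

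In either situation, call a trapezoid of $R$ \emph{true} if it joins an edge of $A$ before $\mu$ to an edge of $A$ after $\mu$. In the first situation, the true trapezoids are $\tau$ and its ancestors with both edges in $A$. In the second, they are the part of $\tau$ beyond $a$ and the subsequent spine trapezoids; the chords that end on the cut join it to the edge after $b$, so they do not contribute. Thus all true trapezoids belong to the cell, and we want the outermost one.

Call a trapezoid of $A$ surrounding $\mu$ \emph{good} if it has a chord whose pocket has no point of $E$ in its interior. This is monotone. It suffices to test the chord infinitesimally close to the inner side. The set $E\setminus A$ consists of $O(1)$ arcs. Such an arc meets the interior of the pocket if and only if it crosses the chord or an arbitrarily chosen point of it lies in the pocket. So a test takes $O(2^k)$ time.

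A chord of a true trapezoid is a chord of $A$ whose pocket lies in $R$. Hence true trapezoids are good. We claim conversely that every good trapezoid is true, and that its chords close to its inner side are chords of $P$. Given this, Theorem \ref{thm:search} and Lemma \ref{lem:two} provide the chords we need.

We prove the claim by induction from the inside out. The innermost trapezoid of $A$ surrounding $\mu$ is $\tau$, or its part beyond $a$, and it has $\mu$ on its inner side. So the claim holds for it. Suppose it holds for $\sigma$ and that the next trapezoid $\sigma'$ is good. Choose a chord $\lambda$ of $\sigma'$ that avoids the abscissae of the corners of $P$ and whose pocket $Q$ has no point of $E$ in its interior. Let $\bar\sigma$ be the trapezoid of $R$ with the same edges as $\sigma$, and let $v$ be its node on the side away from $\mu$.

The interior of $\bar\sigma$ meets $Q$ but meets neither $A$ nor $\lambda$. Hence $\bar\sigma\subseteq Q$, and in particular $v\in Q$. Since $\bar\sigma$ belongs to the cell, $E(v)\subseteq E$. Therefore neither $v$ nor an end of its wall is in the interior of $Q$. It follows that $v$ is a corner of $Q$, and $Q$ and $P$ coincide near $v$. Apart from $v$ and its ends, the wall meets neither $A$ nor $\lambda$, so it lies in $Q$. Its ends are thus on the boundary of $Q$, and $Q$ and $P$ coincide near the whole wall. Now $v$ is the outer node of $\sigma$ in $Q$, and so it is the inner node of $\sigma'$ by Lemma \ref{lem:tree}. Hence the chords of $\sigma'$ close to the wall are chords of $P$, and $\sigma'$ is true.
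\end{proof}

The \emph{handle} of a trapezoid consists of its edges, its nodes, and the supports $S_H,\ldots,S_0$ of the cells containing it. The set $S_H$ consists of the only $H$-block. By Lemma \ref{lem:cells}, $S_k$ is a subset of the at most $16$ $k$-blocks contained in blocks of $S_{k+1}$, and we store it as a mask of $16$ bits. A handle thus has $O(\log n)$ bits, and any $S_k$ can be read from it in $O(\log n)$ time.

Let $\rank(v)$ be the least $k$ such that all trapezoids at the corner $v$ lie in the same $k$-cell. The \emph{weight} of $v$ is
$$w(v)=2^{\rank(v)}\log^3n.$$
Algorithm \ref{alg:cross} turns the handle of a trapezoid $\tau$ at $v$ into that of another trapezoid $\tau'$ at $v$. We call this \emph{crossing} $v$.

\begin{algorithm}[ht]
find $E(v)$ in $S_0$, and from it $\rank(v)$ and a chord of $\tau'$\;
\For{$k\gets\rank(v)-1$ down to $0$}{
  $S_k\gets$ the support of the $k$-cell of $\tau'$, computed by Lemma \ref{lem:support} from the $k$-blocks contained in blocks of $S_{k+1}$\;
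}
\Return{the edges and nodes of $\tau'$ together with $S_H,\ldots,S_0$}\;
\caption{$\texttt{Cross}(\tau,v,\tau')$}
\label{alg:cross}
\end{algorithm}

The trapezoids along an edge $e$ of $P$ form a path in $T$ from one end of $e$ to the other, with monotone abscissae. We call this path the \emph{row} of $e$. A corner $v$ lies on the row of $e$ if and only if $e\in E(v)$, so it lies on at most four rows.

\begin{theorem}\label{thm:nav}
With constant workspace, the handle of the trapezoid containing a given point can be computed in $O(n\log^3n)$ time, and a corner $v$ can be crossed in $O(w(v))$ time. Moreover,
$$\sum_v w(v)=O(n\log^4n).$$
In particular, the trapezoidal decomposition of $P$ can be reported in $O(n\log^4n)$ time and constant workspace.
\end{theorem}

\begin{proof}
For the first handle, find a chord of the trapezoid by scanning $P$, and apply Lemma \ref{lem:support} for $k=H-1,\ldots,0$.

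Consider Algorithm \ref{alg:cross}. A trapezoid is in the same $k$-cell as its parent if and only if it is not $k$-long or has the same pair of $k$-blocks as the parent. So $\rank(v)$ is found in $O(\log n)$ time. By Lemma \ref{lem:cells}(b), the supports with $k\ge\rank(v)$ are the same for $\tau$ and $\tau'$, and the loop correctly computes the others. The time is $O(\log n)+\sum_{k<\rank(v)}O(2^k\log^3n)=O(w(v))$.

If $\rank(v)>k$, then $v$ is the outer node of the outermost trapezoid of some $k$-cell. There are $O(n/2^k)$ such corners by Lemma \ref{lem:cells}(c). Hence
$$\sum_v2^{\rank(v)}\le n+\sum_{k<H}2^{k+1}\cdot O(n/2^k)=O(n\log n).$$
To report the decomposition, walk along the rows of the edges $0,\ldots,n-1$ in turn, and report $(i,j)$ when it is met in the row of $i$. Every corner is crossed at most four times.
\end{proof}

Handles can be copied in constant time, so from now on we use them as pointers into $T$. The weight of a part of $T$ is the sum of the weights of its corners.

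\section{Computing a triangulation}

We use the reduction to monotone polygons from \cite{ci,fm}. In each trapezoid, draw the segment between its nodes. This is a diagonal or an edge of $P$, and it cuts the trapezoid into a part along each of its two edges, one of which may be empty. If the row of $e$ has the corners $v_0,\ldots,v_m$, then the parts along $e$ form the polygon $v_0v_1\cdots v_m$, which is empty for $m=1$. These polygons subdivide $P$ along diagonals, so it suffices to triangulate each of them.

We do so by means of nearest lower neighbors, in the spirit of \cite{ak}. Say that $v_a$ is \emph{lower} than $v_b$ if it is nearer to the line through $e$, with ties broken by index. Call $(a,b)$ a \emph{base} if $a<b$ and every corner strictly between $v_a$ and $v_b$ on the row is higher than both. As no three corners are collinear, all these corners lie strictly beyond the segment $v_av_b$ as seen from $e$. If $b\ge a+2$, let $v_c$ be the lowest of them. Then $(a,c)$ and $(c,b)$ are bases, which we call the \emph{children} of $(a,b)$. The polygon $v_a\cdots v_b$ consists of the triangle $v_av_cv_b$ and the polygons of the children. Starting from $(0,m)$, this defines a triangulation, and Algorithm \ref{alg:tri} reports it.

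\begin{algorithm}[ht]
\ForEach{piece $D$ of the sequence $v_0v_1,\ldots,v_{m-1}v_m$ with $|D|>1$}{
  let $v_g=\midc(D)$;\quad $(a,b)\gets(g,g+1)$\;
  \While{$a$ and $b$ have not left $D$}{
    \eIf{$v_a$ is higher than $v_b$}{
      $c\gets a$; decrease $a$ until $v_a$ is lower than $v_c$ or $a$ leaves $D$\;
    }{
      $c\gets b$; increase $b$ until $v_b$ is lower than $v_c$ or $b$ leaves $D$\;
    }
    \lIf{$a$ and $b$ have not left $D$ and $a<g$}{report $v_av_cv_b$}
  }
}
\caption{$\texttt{TriangulateRow}(v_0,\ldots,v_m)$}
\label{alg:tri}
\end{algorithm}

\begin{theorem}\label{thm:tri}
A triangulation of $P$ can be reported in $O(n\log^5n)$ time and constant workspace.
\end{theorem}

\begin{proof}
A base is split at the higher end $v_c$ of each of its children. The end of the parent missing from a child is the first corner beyond $v_c$ that is lower than $v_c$. Hence the inner loop visits the ancestors of $(g,g+1)$ that lie within $D$. The triangle of a base $(a,b)$ is thus reported for $D$ if and only if the base lies within $D$ and $a<g<b$. This happens exactly for the smallest piece containing the base.

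We process the pieces height by height, and from one end of the row to the other within each height. Then every corner of the row is crossed $O(1)$ times per height. We run the algorithm on each row in turn, so every corner of $P$ is crossed $O(\log n)$ times. The bound follows from Theorem \ref{thm:nav}.
\end{proof}

\section{Computing convex hulls and shortest paths}\label{sec:paths}

A \emph{list} is a sequence of points with increasing abscissae that are consecutive corners on a path in $T$ which we know how to follow in both directions. The first and last points may instead be query points in the adjacent trapezoids, and we give those the weight $\log n$. A pointer into a list is a handle together with a position. Scanning a part $D$ of a list takes $O(w(D))$ time, where $w(D)$ is its weight.

\subsection{Convex hulls}

Suppose that some points of a list are \emph{selected}, and that we can recognize them while scanning. We want their upper hull. If a piece $D$ of the list has selected points in both halves, its \emph{bridge} is the edge joining the halves on the upper hull of its selected points. We find it by a parallel traversal as in \cite{abrahamsen}; the variant below is essentially the algorithm of Pilz described in \cite{stack}.

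\begin{lemma}\label{lem:bridge}
Given a pointer into $D$, the bridge of $D$ can be found in $O(w(D))$ time and constant workspace.
\end{lemma}

\begin{proof}
Let $p$ be the last selected point of $D'$ and $q$ the first of $D''$. Scan to the left from $p$ and to the right from $q$ for a selected point above the line $pq$. When a scan finds one, let it replace $p$ or $q$, respectively, and restart both scans from the current $p$ and $q$. The selected points between $p$ and $q$ always lie below the segment $pq$. So when both scans reach the ends of $D$, we have the bridge.

We alternate single machine instructions of the two scans, each working on its own copy of a pointer. An abandoned scan then costs no more than the successful scan that interrupted it, up to a constant. The successful scans cover disjoint parts of $D$, and the final round takes $O(w(D))$ time.
\end{proof}

Algorithm \ref{alg:hull} finds bridges before recursing, like the algorithm of Kirkpatrick and Seidel \cite{ks}, but it recomputes them instead of storing them.

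\begin{algorithm}[ht]
$a\gets$ the first selected point;\quad $z\gets$ the last selected point\;
$S\gets$ an empty stack;\quad report $a$\;
\While{$a\ne z$}{
  \leIf{$S$ is empty}{$b\gets z$}{$(b,b')\gets$ the bridge of the top piece of $S$}
  \eIf{$a\ne b$}{push the smallest piece containing $a$ and $b$ onto $S$\;}{pop $S$;\quad $a\gets b'$;\quad report $a$\;}
}
\caption{$\texttt{UpperHull}$}
\label{alg:hull}
\end{algorithm}

\begin{lemma}\label{lem:hull}
The upper hull of the selected points in a list of weight $W$ can be reported from left to right, or from right to left, in $O(W\log^2n)$ time and constant workspace.
\end{lemma}

\begin{proof}
By symmetry, consider the first direction. Call a piece \emph{active} if an edge of the whole hull joins its two halves. That edge is then its bridge. The smallest piece containing two given hull corners is active. Algorithm \ref{alg:hull} therefore maintains the following invariant: $a$ is a hull corner, and each piece on $S$ is active and contains in its first half both $a$ and all pieces above it on $S$. So $b$ is a hull corner not before $a$, and $b'$ is the successor of $a$ when $a=b$. As the pieces on $S$ all contain $a$, one bit per height describes the stack.

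A piece $D$ is pushed at most once, since $a$ is in its second half after it is popped. The pieces pushed directly on top of $D$ all contain the same point $b$, and each lies in the second half of the previous one. Hence $D$ is on top in $O(\log n)$ iterations. For the same reason, the stack is empty in $O(\log n)$ iterations. By Lemma \ref{lem:bridge}, the total time is $O(\sum_Dw(D)\log n)=O(W\log^2n)$.
\end{proof}

Let $l$ and $r$ be the leftmost and rightmost corners of $P$, with abscissae $x_l$ and $x_r$. Let $Y$ exceed the absolute values of all ordinates, and put $l^\pm=(x_l-1,\pm Y)$ and $r^\pm=(x_r+1,\pm Y)$. Let $U^+$ be the polygon that follows the boundary of $P$ backwards from $l$ to $r$ and returns via $r^+$ and $l^+$. Let $U^-$ follow it backwards from $r$ to $l$ and return via $l^-$ and $r^-$. Both are simple and counterclockwise, and their corners can be accessed in constant time.

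\begin{theorem}\label{thm:hull}
The corners of the convex hull of $P$ can be reported in order in $O(n\log^6n)$ time and constant workspace.
\end{theorem}

\begin{proof}
Every corner of the upper hull of $P$ is a corner of $U^+$ whose wall reaches the edge $r^+l^+$. Apply Lemma \ref{lem:hull} to the row of that edge, with all points except $l^+$ and $r^+$ selected. The lower hull is obtained from $U^-$ in the same way.
\end{proof}

\subsection{Shortest paths}

Let $q_0$ and $q_1$ be points in the interior of $P$, and let $\tau_1,\ldots,\tau_m$ be the path in $T$ from the trapezoid containing $q_0$ to that containing $q_1$. We can follow this path in both directions, since ancestry in $T$ can be read from the pairs of edges. Put $v_0=q_0$ and $v_m=q_1$, and let $v_i$ be the common node of $\tau_i$ and $\tau_{i+1}$.

The shortest path from $q_0$ to $q_1$ bends only at corners of $P$ and meets every segment contained in $P$ in a connected set. Hence it runs through $\tau_1,\ldots,\tau_m$ in order. If $\tau_i$ and $\tau_{i+1}$ lie on the same side of the wall of $v_i$, they share only $v_i$, and the shortest path passes through that point. We cut the sequence at all such points and treat the sections one after another. After renaming, and a rotation by $\pi$ if necessary, we may thus assume that $v_0,\ldots,v_m$ is a list.

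Now $\tau_i\cap\tau_{i+1}$ is a vertical segment. Call $v_i$ a \emph{floor} if it is the lower end of that segment and a \emph{ceiling} if it is the upper end. The shortest path is \emph{taut}: it is the graph of a piecewise linear function from $v_0$ to $v_m$, it is on or above all floors and on or below all ceilings, and each bend is a right turn at a floor or a left turn at a ceiling.

\begin{observation}\label{obs:taut}
There is only one taut path.
\end{observation}

\begin{proof}
Suppose $f$ and $g$ are taut and $f-g$ has a positive maximum. At the leftmost point where it is attained, $f$ turns right or $g$ turns left. So $f$ is at a floor or $g$ is at a ceiling. Either gives $f\le g$ there, a contradiction.
\end{proof}

We use the funnel algorithm of Lee and Preparata \cite{lee} in the following form. It keeps the last reported point $a$, initially $v_0$. It also keeps the upper hull $F$ of $a$ and the processed floors after $a$, and the lower hull $C$ of $a$ and the processed ceilings after $a$. A ceiling $u$ is processed as follows.
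\begin{enumerate}
\item While $F$ has an edge and $u$ is below the line through its first edge, \emph{advance}: remove that edge, move $a$ to its other end, and report $a$.
\item If $a$ has moved, \emph{reset} $C$ to the single point $a$.
\item \emph{Append} $u$ to $C$, that is, replace $C$ by the lower hull of $C$ and $u$.
\end{enumerate}
Floors are symmetric. We process $v_1,\ldots,v_{m-1}$, then $v_m$ both as a floor and as a ceiling, and finally report $v_m$.

\begin{lemma}\label{lem:funnel}
The reported path is taut.
\end{lemma}

\begin{proof}
Let $s_F$ and $s_C$ be the slopes of the first edges of $F$ and $C$, taken as $-\infty$ and $+\infty$ when the edge is missing. We show that $s_F\le s_C$ after each point. Let a ceiling $u$ be processed. The earlier ceilings after $a$ are on or above the line through the first edge of $F$. Since $F$ is concave, they are on or above each edge removed in step 1 and its extension to the right. So the reported edges respect all floors and ceilings. If $a$ has moved, $u$ is below the line of the last removed edge, and the lower hull of $a$ and the ceilings up to $u$ is the segment $au$. This justifies step 2. The stopping condition of step 1 then ensures $s_F\le s_C$. At the end, the slope of $av_m$ is at most $s_F$ and at least $s_C$. So all three are equal, and the last edge also respects all floors and ceilings.

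Suppose $a$ has just advanced to a floor because of $u$. If the next edge is reported in the same loop, it is the next edge of $F$. Otherwise, its slope is at most the value of $s_C$ at the time, and hence at most the slope of $au$. In both cases the path turns right at $a$. Ceilings are symmetric.
\end{proof}

\begin{theorem}\label{thm:path}
The shortest path between two points in $P$ can be reported in order in $O(n\log^6n)$ time and constant workspace.
\end{theorem}

\begin{proof}
By Observation \ref{obs:taut} and Lemma \ref{lem:funnel}, it suffices to implement $F$; the hull $C$ is symmetric. Only the first edge is ever inspected. We adapt the familiar implementation of a queue by two stacks.

We keep a \emph{frozen} part of the list, and let $G$ be the upper hull of its floors. The invariant is that $F$ begins with the part of $G$ from $a$ to a corner $p$. After that, $F$ either ends, in which case $q=\NULL$, or continues with an edge $pq$ to a point $q$ after the frozen part. The rest of $F$ is not recorded. We keep two suspended runs of Lemma \ref{lem:hull} on the frozen part. One goes from left to right and provides the successor of $a$ on $G$. The other goes from right to left and provides the predecessor of $p$. The second corner of $F$ is the successor of $a$ if $a\ne p$, and it is $q$ otherwise.

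Initially and at a reset, we let $G$ be the single point $a$ and put $p=a$ and $q=\NULL$. When $u$ is appended and lies below the line $pq$, the recorded part of $F$ does not change. If $u$ lies above that line or $q=\NULL$, we put $q=u$. We then move $p$ backwards on $G$ while $p\ne a$ and $u$ is above the line through $p$ and its predecessor. To advance when $a\ne p$, we move $a$ forwards on $G$. To advance when $a=p$, we put $a=q$ and freeze the part of the list from $q$ to the floor appended last. We let $p$ be that floor, put $q=\NULL$, and start two new runs. All operations preserve the invariant.

Each new frozen part begins at a point appended after the previous one was frozen. So the frozen parts are disjoint, and all runs together take $O(W\log^2n)$ time for a section of weight $W$. The other work takes $O(W)$ time. The sections have total weight $O(n\log^4n)$ by Theorem \ref{thm:nav}.
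\end{proof}

\section{Computing visibility polygons and testing simplicity}

A projective map turns the rays from a point into vertical lines. Since $P$ may wind around the point, we apply such a map to a half-plane only.

\begin{theorem}\label{thm:vis}
The visibility polygon of a point $q$ in the interior of $P$ can be reported in order in $O(n\log^4n)$ time and constant workspace.
\end{theorem}

\begin{proof}
Choose affine coordinates with origin $q$ and no corner on the $x$-axis. Let $\delta$ be half the least absolute ordinate of a corner. The visible part of the strip $|y|\le\delta$ is a convex quadrilateral. Let $g$ be its upper side, and let $P^+$ be the part of $P$ that $g$ cuts off from $q$. A point $z$ above the strip is visible if and only if the part of $qz$ with $y\ge\delta$ starts on $g$ and lies in $P^+$. Define
$$\Phi(x,y)=\begin{cases}(x,y)&\text{if }y\le\delta,\\ (\delta x/y,\;2\delta-\delta^2/y)&\text{if }y\ge\delta.\end{cases}$$
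This is a homeomorphism from the plane onto the half-plane $y<2\delta$. On either side of the line $y=\delta$, it maps segments to segments. Above that line, it makes the rays from $q$ vertical.

Subdivide each edge of $P^+$ other than $g$ once: where it crosses $y=\delta$ if it does, and at its midpoint otherwise. Then $\Phi(P^+)$ is a simple polygon with $O(n)$ corners, each accessible in constant time. By general position, the visibility polygon is the closure of its interior, so its part above the strip is the preimage of the trapezoids in the row of $g$. We walk along that row using Theorem \ref{thm:nav} and report the preimages of the top sides. We skip trapezoids of infinitesimal width caused by the shear, and merge consecutive parts of the same edge of $P$. The part below the strip is symmetric.
\end{proof}

To test simplicity, we run the walk on an input that may not be simple and check that its output is a certificate.

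\begin{theorem}\label{thm:simple}
It can be decided in $O(n\log^4n)$ time and constant workspace whether a closed polygonal curve $P$ with $n$ corners in general position is simple.
\end{theorem}

\begin{proof}
Orient $P$ so that it turns left at its leftmost corner, and form $U^+$ and $U^-$ as in Section \ref{sec:paths}. We apply the following test to each curve $Z\in\{P,U^+,U^-\}$. Parametrize $Z$ by $\gamma\colon[0,N]\to\mathbb R^2$, starting at its leftmost corner and with the corners at the integers. Traverse $T$ depth-first with handles as if $Z$ were simple and counterclockwise, always moving between a parent and a child. Reject if an operation is undefined or if the time or space bound for simple inputs is exceeded.

A handle determines parameters $a<a'\le b'<b$ for the four vertices of its trapezoid, where $a$ and $b$ belong to the outer side. We check the following for every handle reached.
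\begin{enumerate}
\item Each of $[a,a']$ and $[b',b]$ lies within one edge, and $\gamma(a)\gamma(a')\gamma(b')\gamma(b)$ is a counterclockwise trapezoid of positive area. Each of the sides $\gamma(a')\gamma(b')$ and $\gamma(b)\gamma(a)$ is vertical of positive length or is a corner of $Z$.
\item The intervals $[a,b]$ of the children subdivide $[a',b']$, and $a'=b'$ if there are no children. The first handle has $[a,b]=[0,N]$.
\item Moving to any child and back reproduces the handle exactly.
\end{enumerate}
If $P$ is simple, all three curves pass, and each corner is crossed $O(1)$ times.

Conversely, suppose all three pass. The moves are deterministic, so by check 3, each traversal explores a well-defined tree of handles. By checks 1 and 2 and induction, the oriented boundaries of the trapezoids in a subtree add up to the arc $\gamma([a,b])$ closed by the segment $\gamma(b)\gamma(a)$, because the other vertical sides cancel. Hence the winding number of $Z$ around a generic point is the number of its trapezoids containing that point. In particular, it is non-negative. The curves $P$, $U^+$, and $U^-$ add up to the simple counterclockwise hexagon $l\,l^-r^-r\,r^+l^+$. So the winding number of $P$ is at most $1$.

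If $P$ is not simple, then by general position two edges $e$ and $f$ cross at a point $z$ that is not a corner. The intervals $[a,a']$ and $[b',b]$ cover $[0,n]$, so by check 1, the trapezoids along $e$ cover a small half-disk at $z$ on the left of $e$. The winding number is therefore $1$ at all generic points of this half-disk. But $f$ passes through it, and the winding number changes across $f$. This is a contradiction.
\end{proof}

\section{Concluding Remarks}

Constant workspace costs at most a polylogarithmic factor in time for the classical linear-time problems considered here. Theorem \ref{thm:nav} may have further uses. An algorithm that keeps $O(1)$ pointers into the trapezoidal decomposition and crosses every corner at most $c$ times can be run without the decomposition, at an extra cost of $O(cn\log^4n)$ time.

We do not expect the exponents of the logarithms to be optimal. Three of the factors come from Theorem \ref{thm:search}, and a faster search would improve all our bounds. With $O(\log n)$ words, the algorithms of \cite{stack,fewvars} for convex hulls and visibility polygons remain faster than ours. We do not know whether any of the six problems can be solved in linear time and constant workspace, as is possible for common tangents \cite{abrahamsen,aw}. It would also be interesting to obtain near-linear time and constant workspace for the shortest path tree and the medial axis.

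\end{document}
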